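\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fz}{\mathbb{F}_{q_0}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\wt}{wt}

\title{Local Properties of Linear Codes:\\ Explicit Constructions over Near-Optimal Alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
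Jeronimo and Shagrithaya showed that every local coordinate-wise linear (LCL) property $\cP$ is avoided by explicit codes whose rate is within $\eps$ of the threshold for random linear codes. Their codes are linear only over a subfield, and have alphabet size $2^{O_\cP(\eps^{-6})}$. Later work reduced this to $2^{O_\cP(\eps^{-3})}$.
We obtain the same guarantee with explicit codes that are linear over their entire alphabet, a field of size $2^{O_\cP(\eps^{-1}\log(1/\eps))}$. The exponent is optimal up to the logarithm.

For additive codes we also control the dependence on the locality $L$. If the constraints are defined over $\F_{q_0}$ and are of $T$ types, alphabet size $(q_0TL/\eps)^{O(L/\eps)}$ suffices. In characteristic $\widetilde\Omega(L^2/\eps)$, alphabet size $q_0^{O(L/\eps)}$ suffices. The last result gives explicit subspace design codes for dimension $L$, over constant-size fields, with the symbol length $O(L/\eps)$ known for random codes.
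\end{abstract}

\section{Introduction}

Random linear codes set the standard for many combinatorial tasks in coding theory, among them list decoding, list recovery and perfect hashing. In each of these tasks, failure is witnessed by a few codewords that obey linear constraints coordinate by coordinate. Levi, Mosheiff and Shagrithaya~\cite{LMS25}, building on~\cite{MRRSW20}, called such properties \emph{local coordinate-wise linear} (LCL). They showed that an LCL property $\cP$ has a threshold rate $R_\cP$, and that a random linear code of rate $R_\cP-\eps$ over a field of size $2^{O_\cP(1/\eps)}$ avoids $\cP$ with high probability.

Jeronimo and Shagrithaya~\cite{JS25} proved that explicit codes over a constant alphabet reach the same rate. They point out two costs: the alphabet is much larger than in the random construction, and the code is linear only over a subfield. This leaves the following question.

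\begin{center}
Can explicit codes match random linear codes in rate, linearity and alphabet size at once?
\end{center}

For every fixed LCL property we show that they can, up to a factor $\log(1/\eps)$ in the number of bits per symbol.

\paragraph{Subspace Designs and Expanders.}
The codes of~\cite{JS25} come from the expander-based procedure of Alon, Edmonds and Luby (AEL)~\cite{AEL95}. Subsequent progress has gone through \emph{subspace design codes}, which attain all LCL thresholds of a given locality simultaneously~\cite{BCDZ25a}. For locality $L$ and gap $\eps$, random additive codes have this property with symbols of length $O(L/\eps)$ over the base field. So do folded Reed--Solomon and multiplicity codes~\cite{GK16}, but their base field grows with the block length.

Goyal, Guruswami and Hsieh~\cite{GGH26} constructed subspace design codes over a fixed field using AEL. The best bound we know is symbol length $O(L/\eps^3)$, due to Cheng, Wu, Zhang and Zhu~\cite{CWZZ26}, who report that Jeronimo obtained it independently over $\F_2$. The extra factor $\eps^{-2}$ is the degree of the graph. We avoid it by using algebraic curves in place of graphs.

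\subsection{Our Results}

\paragraph{Local Properties.}
An LCL property has three parameters. Its \emph{locality} $L$ is the number of codewords in a witness. Its constraints have coefficients in a field $\Fz$. A single witness involves at most $T$ distinct systems of constraints, and always $T\le q_0^{L^2}$.

\begin{theorem}[Informal, see Theorem~\ref{thm:main}]\label{thm:inf}
Let $\cP$ be an LCL property with parameters $L,q_0,T$, and let $0<\eps<R_\cP$. There are explicit codes of rate at least $R_\cP-\eps$ and unbounded length that do not satisfy $\cP$, of each of the following kinds.
\begin{enumerate}
\item[(a)] $\F_Q$-linear codes over $\F_Q$, with $Q=(q_0TL/\eps)^{O(q_0T^2L/\eps)}$.
\item[(b)] Additive codes with alphabet size $(q_0TL/\eps)^{O(L/\eps)}$.
\item[(c)] Additive codes with alphabet size $q_0^{O(L/\eps)}$, provided that the characteristic $p$ of $\Fz$ satisfies $p/\log_2p\ge420L^2/\eps$.
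\end{enumerate}
\end{theorem}

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|c|}
\hline
Work & Bits per symbol, $\cP$ fixed & Linear over the alphabet & Explicit\\
\hline\hline
Random linear codes~\cite{LMS25} & $O(\eps^{-1})$ & yes & no\\ \hline
\cite{JS25} & $O(\eps^{-6})$ & no & yes\\ \hline
\cite{GGH26} & $O(\eps^{-4})$ & no & yes\\ \hline
\cite{CWZZ26} & $O(\eps^{-3})$ & no & yes\\ \hline
Theorem~\ref{thm:inf}(a) & $O(\eps^{-1}\log(1/\eps))$ & yes & yes\\ \hline
\end{tabular}
\caption{Codes of rate $R_\cP-\eps$ that avoid a general LCL property $\cP$.}
\end{table}

\begin{remark}[Optimality]
Fix $L\ge2$ and $R\in(0,1)$. Every sufficiently long code of rate $R$ that is $(\frac{L}{L+1}(1-R-\eps),L)$-list-decodable has alphabet size $2^{\Omega_{L,R}(1/\eps)}$~\cite{AGL24b}. Hence no general theorem of this form can use $o(1/\eps)$ bits per symbol, even for codes that are neither explicit nor linear.
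\end{remark}

\begin{remark}[What remains open]
The ideal statement is Theorem~\ref{thm:inf}(a) with $Q=2^{O_\cP(1/\eps)}$. We have not removed the factor $\log(1/\eps)$ from the exponent. In small characteristic, the additive bound of~\cite{CWZZ26} is better than (b) when $\log T$ is much larger than $\eps^{-2}\log q_0$. Also, the codes of~\cite{JS25} are LDPC and efficiently decodable, and we make neither claim for ours.
\end{remark}

\paragraph{Subspace Design Codes.}
In large characteristic we close the gap between $O(L/\eps^3)$ and the random bound, for all $L$ and $\eps$.

\begin{theorem}[Informal, see Corollary~\ref{cor:design}]\label{thm:infdesign}
Over every finite field of characteristic $\widetilde\Omega(L^2/\eps)$ there are explicit $(R+\eps,L)$-subspace design codes of rate at least $R$, of every length $n\ge5$, with symbol length $O(L/\eps)$. Over an arbitrary finite field, symbol length $O\bigl(\frac L\eps(L^2+\log\frac1\eps)\bigr)$ suffices for infinitely many $n$.
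\end{theorem}

\paragraph{List Decoding.}
For list decoding, $T$ is exponential in $L$. A separate argument lets us replace it by $L$.

\begin{theorem}[Informal, see Corollary~\ref{cor:ld}]\label{thm:infld}
There are explicit codes of rate at least $R$ that are $(\frac{L}{L+1}(1-R-\eps),L)$ average-radius list-decodable. They can be taken additive with alphabet size $(2L/\eps)^{O(L/\eps)}$, or linear over a field of size $(2L/\eps)^{O(L^3/\eps)}$.
\end{theorem}

For comparison, \cite{CWZZ26} yields additive codes with alphabet size $2^{O(L/\eps^3)}$, and the bound of~\cite{AGL24a} for random linear codes is $2^{O(L/\eps)}$.

\paragraph{Related Work.}
Our proofs count zeros of determinants, as Guruswami and Kopparty~\cite{GK16} do for polynomials. The closest earlier results using curves are the following.
\begin{itemize}
\item Guruswami and Xing~\cite{GX12} introduced folded codes on the Garcia--Stichtenoth tower. The codes in (b) are punctured versions of theirs. Subspace designs from function fields were studied in~\cite{GXY18} and by Liu~\cite{Liu26}, whose constant-alphabet codes do not have a small gap. Liu also describes the obstacle for folded and multiplicity codes on curves: the relevant Wronskians can vanish identically.
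\item Alrabiah, Goyal and Guruswami~\cite{AGG26} used Galois conjugates of codewords to obtain explicit Reed--Solomon codes that achieve list-decoding capacity. Xing, Yuan and Zhu~\cite{XYZ26} extended this to algebraic geometry codes over constant-size fields, with list size $O(1/\eps)$ and an efficient decoder. Their codes are linear, and their theorem concerns list decoding only. They need a Galois group generated by elements that each move an $O(\eps)$ fraction of the evaluation points, which makes the field size doubly exponential in $1/\eps$. Part (a) also uses conjugates, but of a single twisted Frobenius map. Lemma~\ref{lem:types} is similar in spirit to the step of~\cite{XYZ26} that discards the zeros of boundedly many minors.
\end{itemize}

\subsection{Organization}
Section~\ref{sec:overview} outlines the proofs and Section~\ref{sec:prelim} sets up notation. Section~\ref{sec:warm} gives the simplest construction, that of part (b). Section~\ref{sec:main} gives the other two and proves Theorem~\ref{thm:inf}. Theorems~\ref{thm:infdesign} and~\ref{thm:infld} are proved in Section~\ref{sec:cons}.

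\section{Technical Overview}\label{sec:overview}

As in~\cite{JS25}, we first pass to an implied profile. After this step we have subspaces $V_1,\dots,V_n$ of $\Fz^r$ that impose, on average, at least $(R+\eps)\dim U$ conditions on every subspace $U$. We must rule out a nonzero $r$-tuple of codewords whose $i$th symbols lie in $V_i$ for all $i$.

In a folded evaluation code over a function field $K$, such a tuple is a vector $f\in K^r$. Let $\sigma$ be the folding automorphism and let $E$ be the $K$-span of $f,\sigma f,\sigma^2f,\dots$. If $E$ has a basis of constant vectors, the constraints force a nonzero determinant to have more zeros than poles. Over a field of constant size, however, $E$ need not be constant. Its value $E(P)$ then varies with the point $P$, and may meet $V_i$ in a large subspace exactly where $V_i$ is imposed.

We measure this variation by the \emph{height} $h(E)$. It lowers the number of available zeros by $h(E)$, and it saves at most $T\cdot h(E)$ conditions over the whole curve. Since $E$ is $\sigma$-invariant, every saving is repeated along a full orbit. If the code uses only a $1/T$ fraction of each orbit, the loss outweighs the saving. This gives part (b).

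A linear code cannot be folded in this way. For part (a) we add together $T$ algebraic geometry codes of rate $R/T$, after multiplying the $j$th by an $m$th root of $x-\alpha_j$. These roots lie in $\F_{q^m}$. Raising a codeword to the $q$th power conjugates its $j$th component and multiplies it by a function $z_j$ of degree $O(n/m)$. This operation takes the place of $\sigma$, and $m=O_\cP(1/\eps)$ makes its cost in degree negligible. Its $m$th power fixes every codeword, but acts on the components by the distinct functions $z_j^m$. So $E$ splits into one summand per component. Each component has low rate, and the height again outweighs the saving.

For part (c) we replace $\sigma$ by a derivation. Then $E$ is defined over $K^p$, so a nonconstant $E$ has height at least $p$ times the least degree of a nonconstant function. On a suitable tower this exceeds the whole supply of zeros. Hence $E$ is constant, and $T$ plays no role.

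\section{Preliminaries}\label{sec:prelim}

\subsection{Codes and Local Properties}

Fix a finite field $\Fz$. Every alphabet $\Sigma$ is a vector space over $\Fz$, and every code $\cC\subseteq\Sigma^n$ is \emph{additive}, meaning $\Fz$-linear. Its rate is $\log_{|\Sigma|}|\cC|/n$. A family of codes is \emph{explicit} if a generator matrix can be computed deterministically in time polynomial in $n$, the other parameters being fixed. Throughout, $R,\eps>0$ are rational and
\[
\lambda:=R+\eps\le1 .
\]

\begin{definition}[Profiles]
A \emph{profile} of locality $r$ and length $n$ is a tuple $\cV=(V_1,\dots,V_n)$ of subspaces of $\Fz^r$. A tuple $(c_1,\dots,c_r)$ of words in $\Sigma^n$ \emph{satisfies} $\cV$ if $\sum_b a_bc_b[i]=0$ for all $i\in[n]$ and $a\in V_i^\perp$. A code \emph{excludes} $\cV$ if the zero tuple is the only tuple of codewords that satisfies $\cV$.
\end{definition}

We keep the same letter for a subspace and for its span over an extension field. For a subspace $U\subseteq\F^r$, where $\F$ is any field containing $\Fz$, put
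\[
\rk_i(U):=\dim U-\dim(U\cap V_i),\qquad
\Phi(\cV,U,\mu):=\mu\dim U-\frac1n\sum_{i=1}^n\rk_i(U).
\]
This is the potential of~\cite{LMS25,JS25}. We call $U$ \emph{distinguishing} if it lies in no hyperplane $\{y:y_a=y_b\}$ with $a\ne b$.

\begin{definition}[LCL properties and thresholds]
An \emph{$L$-LCL property} $\cP$, for $L\ge2$, is a collection of profiles of locality $L$. A code \emph{satisfies} $\cP$ if some $L$ pairwise distinct codewords satisfy a profile in $\cP$. We write $T_\cP$ for the largest number of distinct subspaces in one profile of $\cP$.

The threshold $R_\cV$ is the least $\mu\in[0,1]$ for which some distinguishing $U$ has $\Phi(\cV,U,\mu)\ge\Phi(\cV,W,\mu)$ for all $W\subseteq U$. We put $R_\cP:=\inf_{\cV\in\cP}R_\cV$.
\end{definition}

Here $U$ and $W$ range over a fixed finite extension of $\Fz$, and our results hold for every choice of it. A property in the sense of~\cite{JS25} is of this form once each constraint matrix is replaced by its kernel.

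\begin{lemma}\label{lem:descent}
For every $\cV$ and $\mu$, some subspace $W\subseteq\Fz^r$ maximizes $\Phi(\cV,\cdot,\mu)$ over every extension field of $\Fz$.
\end{lemma}
\begin{proof}
Over any field, $\Phi(\cV,\cdot,\mu)$ takes finitely many values and is supermodular. So the sum of two maximizers is a maximizer, and there is a largest one. Over an algebraically closed field, the coordinatewise map $y\mapsto y^{q_0}$ permutes the subspaces and preserves each $V_i$. It therefore fixes the largest maximizer, whose reduced echelon basis thus has entries in $\Fz$. This maximizer is then the span of the largest maximizer $W$ over $\Fz$. Every field lies in an algebraically closed one, so $W$ is as required.
\end{proof}

\begin{definition}[Dense profiles]
A profile is \emph{$\lambda$-dense} if $\sum_i\rk_i(U)\ge\lambda n\dim U$ for all $U\subseteq\Fz^r$.
\end{definition}

By Lemma~\ref{lem:descent}, the same inequality then holds over every extension field.

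\subsection{Function Fields and Heights}

See~\cite{Sti09} for background. Let $K$ be a function field with finite constant field $\F\supseteq\Fz$. A place $P$ has valuation $v_P$ and valuation ring $\cO_P$. The degree of a nonzero function is the degree of its pole divisor, and also that of its zero divisor. The Riemann--Roch space $\cL(D)$ has dimension at least $\deg D+1-g$, where $g$ is the genus. For a vector over $K$, let $v_P$ denote the minimum valuation of its coordinates.

Let $E\subseteq K^N$ be a subspace with basis $y_1,\dots,y_d$, and let $\omega=y_1\wedge\dots\wedge y_d$. The \emph{height} of $E$ is
\[
h(E):=-\sum_Pv_P(\omega)\deg P,\qquad h(0):=0.
\]
It does not depend on the basis, since principal divisors have degree zero. For the reduced echelon basis, one coordinate of $\omega$ is $1$, and each nonzero entry of the basis is a coordinate of $\omega$ up to sign. Hence $h(E)\ge0$, and
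\begin{equation}\label{eq:entry}
\text{every nonzero entry of the reduced echelon basis of $E$ has degree at most $h(E)$.}
\end{equation}

The module $E\cap\cO_P^N$ is a direct summand of $\cO_P^N$. We call a basis $e_1,\dots,e_d$ of it a \emph{local basis}. It satisfies $v_P(e_1\wedge\dots\wedge e_d)=0$. If $P$ is rational, then
\[
E(P):=\{y(P):y\in E\cap\cO_P^N\}\subseteq\F^N
\]
has basis $e_1(P),\dots,e_d(P)$. For $E_1\oplus E_2\subseteq K^{N_1}\oplus K^{N_2}$, the height is $h(E_1)+h(E_2)$ and the value at $P$ is $E_1(P)\oplus E_2(P)$.

\begin{lemma}[Counting zeros]\label{lem:det}
Let $y_1,\dots,y_d$ be a basis of $E\subseteq K^N$ with $y_a\in\cL(D_a)^N$. Let $\cS$ be a set of rational places outside the supports of the $D_a$. For each $P\in\cS$, let $\pi_P$ be a linear map on $\F^N$ that vanishes at $y_1(P),\dots,y_d(P)$. Then
\[
h(E)+\sum_{P\in\cS}\dim\pi_P(E(P))\le\sum_{a=1}^d\deg D_a .
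\]
\end{lemma}
\begin{proof}
Let $\omega=y_1\wedge\dots\wedge y_d$. For $P\in\cS$, express the $y_a$ in a local basis by a matrix $A$ over $\cO_P$. The vectors $y_a(P)$ lie in $E(P)\cap\ker\pi_P$, so $A(P)$ has corank at least $\dim\pi_P(E(P))$. Thus $v_P(\omega)=v_P(\det A)\ge\dim\pi_P(E(P))$. At every other place, $v_P(\omega)\ge-\sum_av_P(D_a)$. Now sum over all places.
\end{proof}

\begin{lemma}[Cutting by a hyperplane]\label{lem:cut}
Let $a$ be a linear form with coefficients in $\F$ that does not vanish identically on $E$. Then $a$ vanishes on $E(P)$ for at most $h(E)-h(E\cap\ker a)$ rational places $P$.
\end{lemma}
\begin{proof}
Let $\omega$ be the wedge of a basis of $E$. Its contraction $\omega'$ with $a$ is a nonzero multiple of the wedge of a basis of $E\cap\ker a$. At any place $P$, write $\omega=c\,e_1\wedge\dots\wedge e_d$ in a local basis. Then $\omega'=c\sum_b\pm a(e_b)\bigwedge_{b'\ne b}e_{b'}$. So $v_P(\omega')\ge v_P(c)=v_P(\omega)$, and the inequality is strict if $a$ vanishes on $E(P)$. Now sum over all places.
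\end{proof}

Our first two constructions use the following tower.

\begin{fact}[Garcia--Stichtenoth~\cite{GS96}]\label{fact:gs}
Let $q=\ell^2$ for a prime power $\ell$, and let $K=\F_q(x_0,\dots,x_t)$ with
$x_{j+1}^\ell+x_{j+1}=x_j^\ell/(x_j^{\ell-1}+1)$. Put $x=x_0$ and $\Delta=\ell^t$. Then $[K:\F_q(x)]=\Delta$, and $K$ has genus at most $\ell\Delta$. The function $x$ has a single pole $P_\infty$, which is rational and of order $\Delta$. For each $\alpha\in\F_q$ with $\alpha^\ell+\alpha\ne0$, there are $\Delta$ rational places with $x(P)=\alpha$.
\end{fact}

We call these $(\ell^2-\ell)\Delta$ places \emph{split}. A basis of $\cL(kP_\infty)$ and its values at the split places can be computed in time polynomial in $k$ and $\Delta$~\cite{SAKSD01,Hes02}.

\section{Warm Up: Construction of Additive Codes}\label{sec:warm}

\subsection{Stable Profiles}

The next definition extends density to subspaces that vary along a curve, at a price proportional to their height.

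\begin{definition}[Stable profiles]
A profile $\cV$ of locality $r$ and length $n$ is \emph{$(\lambda,M)$-stable} if
\begin{equation}\label{eq:stable}
\sum_{i=1}^n\sum_{j=0}^{s-1}\rk_i(E(P_{i,j}))+M\,h(E)\ge\lambda ns\dim E
\end{equation}
for every function field $K$ as above, every $s\ge1$, all distinct rational places $P_{i,j}$ of $K$, and every subspace $E\subseteq K^r$.
\end{definition}

\begin{lemma}\label{lem:types}
A $\lambda$-dense profile with at most $T$ distinct subspaces is $(\lambda,T)$-stable.
\end{lemma}
\begin{proof}
Fix one subspace $V=V_i$ of the profile, and let $\rho=\rk_i(E)$. Choose forms $a_1,\dots,a_\rho\in V^\perp$, with coefficients in $\Fz$, that are independent on $E$. Put $E_0=E$ and $E_b=E_{b-1}\cap\ker a_b$.

At a rational place $P$, the forms $a_b$ that do not vanish on $E_{b-1}(P)$ are independent on $E(P)$. Indeed, if $b$ is the largest index in a linear relation among them, then all the other forms in that relation vanish on $E_{b-1}(P)$. By Lemma~\ref{lem:cut}, the sum of $\rho-\rk_i(E(P))$ over any set of rational places is therefore at most
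\[
\sum_{b=1}^{\rho}\bigl(h(E_{b-1})-h(E_b)\bigr)\le h(E).
\]
Apply this to each of the at most $T$ subspaces, with the places $P_{i,j}$ that belong to it. The left side of \eqref{eq:stable} is then at least $s\sum_i\rk_i(E)$. By density over $K$, this is at least $\lambda ns\dim E$.
\end{proof}

In particular, the \emph{zero profile}, with $r=1$ and all $V_i=0$, is $\lambda$-dense and $(\lambda,M)$-stable for all $M\ge1$. In each construction we show that no nonzero tuple of \emph{messages} has an encoding that satisfies the given profile. Applied to the zero profile, this shows that the encoding is injective.

\subsection{Proof for Additive Codes}

\begin{theorem}\label{thm:add}
Let $L,M\ge1$ be integers and $w=\lceil L/\eps\rceil$. For infinitely many $n$ there is an explicit additive code of length $n$, rate at least $R$ and alphabet size at most $(q_0Mw)^{2w}$ that excludes every $(\lambda,M)$-stable profile of locality at most $L$.
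\end{theorem}
\begin{proof}
Let $\ell$ be the least power of $q_0$ exceeding $Mw$, so that $Mw+1\le\ell\le q_0Mw$. Take $K$ from Fact~\ref{fact:gs}, and let $\gamma$ generate $\F_\ell^*$. The substitution $x_j\mapsto\gamma x_j$ preserves the defining equations, so it gives an automorphism $\sigma$ of $K$ over $\F_q$. This automorphism fixes $P_\infty$ and permutes the split places. Since $x\neq0$ at a split place, they fall into $n=\ell\Delta$ orbits of size $\ell-1$. Label them $P_{i,j}$, with $i\in[n]$ and $j$ modulo $\ell-1$, so that $(\sigma f)(P_{i,j})=f(P_{i,j+1})$.

Let $k=\lceil Rwn\rceil+n-1$. The message space is $\cL(kP_\infty)$, which has dimension at least $Rwn$ because $g\le n$. The $i$th symbol of the encoding of $f$ is
\[
\bigl(f(P_{i,0}),\dots,f(P_{i,w-1})\bigr)\in\F_q^w .
\]

Suppose that a nonzero $f\in\cL(kP_\infty)^r$, with $r\le L$, has an encoding that satisfies a $(\lambda,M)$-stable profile. Then $f(P_{i,j})\in V_i$ for $0\le j<w$. Let $d\le r$ be maximal such that $f,\sigma f,\dots,\sigma^{d-1}f$ are independent over $K$, and let $E$ be their span. Then $\sigma^df\in E$, so $\sigma E=E$. Hence $E(P_{i,j})$ does not depend on $j$. Put $X=\sum_i\rk_i(E(P_{i,0}))$ and $w'=w-L+1\geq 1$.

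For $0\le j<w'$ and $0\le a<d$ we have $(\sigma^af)(P_{i,j})=f(P_{i,j+a})\in V_i$. Apply Lemma~\ref{lem:det} at these places, with the quotient maps modulo $V_i$, to get
\[
h(E)+w'X\le dk .
\]
Stability, applied to the full orbits, gives $X+\frac{M}{\ell-1}h(E)\ge\lambda nd$. As $Mw'\le\ell-1$, it follows that
\[
w'\lambda nd\le w'X+h(E)\le dk<dn(Rw+1).
\]
So $\eps w<1+\lambda(L-1)\le L$, which contradicts the choice of $w$. In particular the encoding is injective, and the rate is at least $R$.
\end{proof}

\section{Constructions for Local Properties}\label{sec:main}

\subsection{Linear Codes}

\begin{theorem}\label{thm:lin}
Let $L,M\ge1$ be integers, let $\ell$ be the least power of $q_0$ with $\ell\ge M^2L/\eps+1$, and let $Q=\ell^{2(\ell-1)}$. For infinitely many $n$ there is an explicit $\F_Q$-linear code in $\F_Q^n$ of rate at least $R$ that excludes every $(\lambda,M)$-stable profile of locality at most $L$.
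\end{theorem}

\paragraph{The Construction.}
Put $q=\ell^2$ and $m=\ell-1$, so that $Q=q^m$. Let $K_0$ be the field of Fact~\ref{fact:gs}, and let $K=\F_QK_0$ be its constant field extension. Let $P_1,\dots,P_n$ be all the split places, viewed as rational places of $K$. Then $n=m\ell\Delta$ and $g\le n/m$.

The polynomial $\alpha^\ell+\alpha$ has $\ell\ge M$ roots in $\F_q$. Choose distinct roots $\alpha_1,\dots,\alpha_M$, and define
\[
z_j:=(x-\alpha_j)^{\ell+1}\in K_0 .
\]
The only pole of $z_j$ is $P_\infty$, and its order is $(\ell+1)\Delta\le2n/m$.

For $i\in[n]$ and $j\in[M]$, let $u_{ij}$ be any $m$th root of $x(P_i)-\alpha_j\in\F_q^*$. Since $q-1=m(\ell+1)$, we have
\begin{equation}\label{eq:kummer}
u_{ij}^q=z_j(P_i)\,u_{ij},\qquad z_j(P_i)\in\F_q,\qquad z_j(P_i)^m=1 .
\end{equation}
Iterating the first identity gives $u_{ij}^{Q}=u_{ij}$, so $u_{ij}\in\F_Q^*$.

Let $k=\lceil Rn/M\rceil+n/m-1$. A message is a tuple $(f_1,\dots,f_M)$ of functions in $\cL(kP_\infty)\subseteq K$. The $i$th symbol of its encoding is
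\[
\sum_{j=1}^Mu_{ij}\,f_j(P_i)\in\F_Q .
\]
This map is $\F_Q$-linear, and the message space has dimension at least $M(k+1-g)\ge Rn$.

\begin{proof}[Proof of Theorem~\ref{thm:lin}]
Let $\cV$ be $(\lambda,M)$-stable, of locality $r\le L$. We write an $r$-tuple of messages as $f=(f_1,\dots,f_M)$ with $f_j\in\cL(kP_\infty)^r$. Define
\[
\pi_i:(\F_Q^r)^M\to\F_Q^r/V_i,\qquad\pi_i(y_1,\dots,y_M)=\sum_ju_{ij}y_j+V_i .
\]
The encoding of $f$ satisfies $\cV$ exactly when $\pi_i(f(P_i))=0$ for all $i$. Suppose that this holds for some $f\ne0$.

\emph{Step 1: a twisted Frobenius map.}
Let $\sigma$ be the automorphism of $K$ that fixes $K_0$ and raises constants to the $q$th power. It has order $m$ and preserves every space $\cL(k'P_\infty)$. Since $P_i$ is rational over $\F_q$, we have $(\sigma y)(P_i)=y(P_i)^q$ whenever $y$ is regular at $P_i$. Define a $\sigma$-semilinear map on $(K^r)^M$ by
\[
S(y_1,\dots,y_M):=(z_1\,\sigma y_1,\dots,z_M\,\sigma y_M).
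\]
If $y$ is regular at $P_i$, then \eqref{eq:kummer} gives
\[
\sum_ju_{ij}\,(Sy)_j(P_i)=\Bigl(\sum_ju_{ij}\,y_j(P_i)\Bigr)^q,
\]
with the power taken coordinatewise. The space $V_i$ is defined over $\Fz\subseteq\F_q$, so it is closed under this power. Therefore
\begin{equation}\label{eq:allsat}
\pi_i\bigl((S^af)(P_i)\bigr)=0\qquad\text{for all }a\ge0,\ i\in[n].
\end{equation}
The entries of $S^af$ lie in $\cL((k+2an/m)P_\infty)$.

\emph{Step 2: the span splits.}
Let $d$ be maximal such that $f,Sf,\dots,S^{d-1}f$ are independent over $K$, and let $E$ be their span. Then $1\le d\le ML$ and $SE\subseteq E$. Since $\sigma$ fixes each $z_j$ and has order $m$, the map $S^m$ is $K$-linear and multiplies the $j$th block by
\[
z_j^m=(x-\alpha_j)^{q-1}.
\]
These $M$ elements of $K$ are distinct. So the projection onto each block is a polynomial in $S^m$ over $K$, and preserves $E$. Hence $E=E_1\oplus\dots\oplus E_M$ for some subspaces $E_j\subseteq K^r$.

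\emph{Step 3: counting.}
We have $h(E)=\sum_jh(E_j)$ and $E(P_i)=\bigoplus_jE_j(P_i)$. As $u_{ij}\ne0$, the space $\pi_i(E(P_i))$ contains the image of each $E_j(P_i)$ modulo $V_i$. Its dimension is thus at least the average over $j$ of $\rk_i(E_j(P_i))$. Stability with $s=1$ now gives
\[
h(E)+\sum_i\dim\pi_i(E(P_i))\ \ge\ \frac1M\sum_j\Bigl(M\,h(E_j)+\sum_i\rk_i(E_j(P_i))\Bigr)\ \ge\ \frac{\lambda nd}{M}.
\]
By \eqref{eq:allsat} and Lemma~\ref{lem:det}, the left side is at most
\[
\sum_{a=0}^{d-1}\Bigl(k+\frac{2an}m\Bigr)=d\Bigl(k+\frac{(d-1)n}m\Bigr)<d\Bigl(\frac{Rn}M+\frac{dn}m\Bigr).
\]
Therefore $\eps<Md/m\le M^2L/m$, which contradicts the choice of $\ell$. In particular the encoding is injective, and the rate is at least $R$.
\end{proof}

\subsection{Large Characteristic}

\begin{theorem}\label{thm:char}
Let $L\ge1$, and suppose that the characteristic $p$ of $\Fz$ satisfies $p/\log_2p\ge420L^2/\eps$. Let $w=\lceil2L/\eps\rceil$. For every $n\ge5$ there is an explicit additive code in $(\Fz^{2w})^n$ of rate at least $R$ that excludes every $\lambda$-dense profile of locality at most $L$.
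\end{theorem}

Since $w\le3L/\eps$, the hypothesis gives $p/\log_2p\ge140Lw$. In particular $p>w$ and $p>32$.

\paragraph{The Tower.}
Let $\F=\F_{q_0^2}$, which contains $\F_{p^2}$. Define
\[
K_t=\F(x_0,\dots,x_t),\qquad x_{j+1}^2=\frac{x_j^2+1}{2x_j},
\]
and put $x=x_0$ and $\Delta=2^t$. We need one result about this tower.

\begin{fact}[Garcia--Stichtenoth--R\"uck~\cite{GSR03}]\label{fact:gsr}
For odd $p$, the function field defined by these equations over $\F_{p^2}$ has at least $2(p-1)\Delta$ rational places.
\end{fact}

The other properties we use can be read off the equations. By induction, $[K_t:\F(x)]=\Delta$, and $x$ has a single pole $P_\infty$, at which $x_j$ has a pole of order $2^{t-j}$. Comparing degrees on the two sides of each equation shows that every $x_j$ has degree $\Delta$.

Let $\Lambda=\{0,\infty,\pm1,\pm\sqrt{-1}\}$. Adjoining $x_{j+1}$ is ramified only where $x_j\in\Lambda$, and $x_{j+1}\in\Lambda$ implies $x_j\in\Lambda$. So $K_t/\F(x)$ is tame and is unramified outside $\Lambda$. The Hurwitz formula gives $g\le2\Delta$. Call a place \emph{good} if it comes from a rational place over $\F_{p^2}$ and $x(P)\notin\Lambda$. By Fact~\ref{fact:gsr} there are at least $(2p-8)\Delta$ good places.

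Let $\partial=d/dx$, whose kernel is $K_t^p$. Let $B$ be the zero divisor of $x^5-x$, so that $\deg B=5\Delta$. The derivation $\partial$ does not lower valuations at $P_\infty$. At a place $P$ in the support of $B$, it lowers them by at most the ramification index, which is $v_P(B)$. At every other place it preserves regularity and lowers valuations by at most one. Thus, for $k\ge0$ and effective $D$,
\begin{equation}\label{eq:poles}
\partial^b\cL(kP_\infty)\subseteq\cL(kP_\infty+bB),\qquad
\partial^b\cL(D)\subseteq\cL((b+1)D+bB).
\end{equation}

We next show that $K_t$ has no nonconstant functions of small degree. The proof applies the determinant method of St\"ohr and Voloch~\cite{SV86} to products of shifts of such a function.

\begin{lemma}\label{lem:gon}
If $p>32$, every nonconstant $f\in K_t$ has degree at least $2^t/(14\log_2p)$.
\end{lemma}
\begin{proof}
Taking $p$th roots lowers the degree, so assume $f\notin K_t^p$. Then the expansion of $f$ in powers of $1/x_t$ at $P_\infty$ has a term with exponent prime to $p$. Let $e$ be the least such exponent. Separating the earlier terms, write $f=f'+f''$ with $f'\in K_t^p$ and $v_{P_\infty}(f'')=e$.

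\emph{Step 1: many independent functions.}
Choose $s=2^\kappa$ with $p/4<s\le p/2$. Let $K'=K_{t+\kappa-1}$ and $\Delta'=2^{t+\kappa-1}$. For $0\le i<\kappa$, the shift $x_j\mapsto x_{j+i}$ is an embedding $\iota_i:K_t\to K'$. Its image has index $2^{\kappa-1}$, because $x_i$ has degree $\Delta'$ in $K'$. The place $P_\infty$ of $K'$ is a pole of $x_i$, so it lies over the place $P_\infty$ of $K_t$ under $\iota_i$. The ramification index is the pole order of $x_{t+i}$, namely $2^{\kappa-1-i}$.

Let $y\in(K')^s$ list the products $\prod_{i\in I}\iota_i(f)$ for $I\subseteq\{0,\dots,\kappa-1\}$. Then $y\in\cL(D)^s$, where $D$ is the sum of the pole divisors of the $\iota_i(f)$, and
\begin{equation}\label{eq:degD}
\deg D=\kappa\,2^{\kappa-1}\deg f .
\end{equation}
Over $(K')^p$, the entries of $y$ span the same space as the products $\prod_{i\in I}\iota_i(f'')$. The latter have valuations $0,e,2e,\dots,(s-1)e$ at $P_\infty$, which are distinct modulo $p$. So the entries of $y$ are independent over $(K')^p=\ker\partial$. By the Wronskian criterion,
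\[
W:=\det(y,\partial y,\dots,\partial^{s-1}y)\ne0 .
\]

\emph{Step 2: a function with many zeros.}
Let $\varphi$ be the field endomorphism of $K'$ that fixes $\F$ and sends each $x_j$ to $x_j^{p^2}$. Its image has index $p^2$, so $\varphi y\in\cL(D')^s$ for an effective divisor $D'$ of degree $p^2\deg D$. Let $W_b$ be the determinant $W$ with the row $\partial^by$ replaced by $\varphi y$. By Cramer's rule, the $W_b$ are not all zero. Let $a$ be the largest index with $W_a\ne0$.

Let $P$ be a good place of $K'$ outside the support of $D$, with local parameter $z=x-x(P)$. Functions defined over $\F_{p^2}$ have expansions in $\F_{p^2}((z))$, and $\varphi$ raises them to the power $p^2$. By $\F$-linearity, $\varphi$ acts on all expansions by $z\mapsto z^{p^2}$. Together with Taylor's formula, which applies since $s\le p$, this gives
\[
\varphi y\equiv y(P)\equiv\sum_{b<s}\frac{(-z)^b}{b!}\,\partial^by\pmod{z^s}.
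\]
Hence $W_b\equiv\frac{(-z)^b}{b!}W\pmod{z^s}$ for every $b$. If $a=s-1$, then $z^{s-1}$ divides $W_a$. If $a<s-1$, then $W_{a+1}=0$ shows that $z^s$ divides $z^{a+1}W$, and again $z^{s-1}$ divides $W_a$.

\emph{Step 3: counting.}
There are at least $(2p-8)\Delta'-\deg D$ such places $P$. Bounding the poles of $W_a$ by \eqref{eq:poles}, we get
\[
(s-1)\bigl((2p-8)\Delta'-\deg D\bigr)\le\Bigl(p^2+\frac{s(s+1)}2\Bigr)\deg D+\frac52s(s-1)\Delta'.
\]
We have $s(s+1)/2\le p^2/4$ and $s-1\ge p/5$. Dividing by $s-1$ gives
\[
\frac p2\,\Delta'\le\Bigl(2p-8-\frac{5s}2\Bigr)\Delta'\le\Bigl(\frac{25p}4+1\Bigr)\deg D\le7p\deg D .
\]
By \eqref{eq:degD}, $\deg f\ge2^t/(14\kappa)$, and $\kappa\le\log_2p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Choose $\Delta=2^t$ with $5\Delta\le n<10\Delta$, and distinct good places $P_1,\dots,P_n$ of $K=K_t$. Let $k=\lceil Rwn\rceil+2\Delta-1$. The message space is $\cL(kP_\infty)$, of dimension at least $Rwn$ over $\F$. The $i$th symbol of the encoding of $f$ is
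\[
\bigl(f(P_i),(\partial f)(P_i),\dots,(\partial^{w-1}f)(P_i)\bigr)\in\F^w\cong\Fz^{2w}.
\]
The code is explicit. Indeed, $K=\F(x,x_t)$, since $x_t$ has a simple pole at the totally ramified place $P_\infty$. Successive elimination gives the equation between $x$ and $x_t$, which has bidegree $(\Delta,\Delta)$. From it, the Riemann--Roch space and the local expansions are computed in polynomial time~\cite{Hes02}.

Suppose that a nonzero $f\in\cL(kP_\infty)^r$, with $r\le L$, has an encoding that satisfies a $\lambda$-dense profile. Let $d\le r$ be maximal such that $f,\partial f,\dots,\partial^{d-1}f$ are independent over $K$, and let $E$ be their span. Then $\partial E\subseteq E$. By \eqref{eq:poles}, $\partial^af\in\cL(D_a)^r$ for $D_a=kP_\infty+aB$, and
\begin{equation}\label{eq:budget}
\sum_{a<d}\deg D_a\le dk+\frac{d(d-1)}2\,n<dn\Bigl(Rw+\frac L2\Bigr).
\end{equation}
As $Rw+L/2\le w$, Lemma~\ref{lem:det} with $\cS=\emptyset$ gives $h(E)<10Lw\Delta$.

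The derivative of a vector in the reduced echelon basis of $E$ lies in $E$ and is zero at every pivot. It is therefore zero, so all entries of this basis are $p$th powers. By Lemma~\ref{lem:gon}, a nonconstant entry would have degree at least $p\Delta/(14\log_2p)\ge10Lw\Delta$. This is impossible by \eqref{eq:entry}. So $E$ is spanned by a subspace $U\subseteq\F^r$.

Write $f$ in coordinates on $U$, and let $W=\det(f,\partial f,\dots,\partial^{d-1}f)$. This is a nonzero element of $\cL(\sum_aD_a)$, and a change of coordinates on $U$ multiplies it by a nonzero constant. Given $i$, choose the coordinates so that $\rk_i(U)$ of them vanish on $U\cap V_i$. We have $(\partial^bf)(P_i)\in U\cap V_i$ for all $b<w$. Since $w<p$, these $\rk_i(U)$ coordinates of $f$ vanish to order at least $w$ at $P_i$. Hence $v_{P_i}(W)\ge(w-L+1)\rk_i(U)$. Density and \eqref{eq:budget} give
\[
(w-L+1)\lambda nd<dn\Bigl(Rw+\frac L2\Bigr).
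\]
So $\eps w<L/2+\lambda(L-1)<2L$, a contradiction. In particular the encoding is injective, and the rate is at least $R$.
\end{proof}

\subsection{Main Result}

The next lemma is the passage to an implied profile from~\cite{JS25}, which goes back to~\cite{MRRSW20,LMS25}. We prove it in the form we need.

\begin{lemma}\label{lem:implied}
Let $\cV$ have locality $L\ge2$ and $R_\cV\ge\lambda$. There is a surjective linear map $\psi:\Fz^L\to\Fz^r$ whose kernel is not distinguishing, such that $\psi(\cV):=(\psi(V_1),\dots,\psi(V_n))$ is $\lambda$-dense.
\end{lemma}
\begin{proof}
For $0\le\mu<\lambda$, let $W_\mu$ be a maximizer as in Lemma~\ref{lem:descent}. It is not distinguishing, since otherwise $R_\cV\le\mu$. As $\Fz^L$ has finitely many subspaces, a single $W$ equals $W_\mu$ along a sequence $\mu\to\lambda$. By continuity, $W$ maximizes $\Phi(\cV,\cdot,\lambda)$. Let $\psi$ be a surjection with kernel $W$.

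Every subspace of $\Fz^r$ is $\psi(U)$ for some $U\supseteq W$. For such $U$ we have $\psi(U)\cap\psi(V_i)=\psi(U\cap V_i)$, which has dimension $\dim(U\cap V_i)-\dim(W\cap V_i)$. Therefore
\[
\Phi(\psi(\cV),\psi(U),\lambda)=\Phi(\cV,U,\lambda)-\Phi(\cV,W,\lambda)\le0.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:main}
Let $L\ge2$ and $T\ge1$ be integers, and let $R,\eps>0$ with $R+\eps\le1$. Each of the following explicit families has rate at least $R$ and satisfies no $L$-LCL property $\cP$ over $\Fz$ with $T_\cP\le T$ and $R_\cP\ge R+\eps$.
\begin{enumerate}
\item[(a)] The $\F_Q$-linear codes of Theorem~\ref{thm:lin} with $M=T$. Here $Q\le\ell^{2\ell}$ with $\ell\le2q_0T^2L/\eps$.
\item[(b)] The additive codes of Theorem~\ref{thm:add} with $M=T$. Their alphabet size is at most $(q_0T\lceil L/\eps\rceil)^{2\lceil L/\eps\rceil}$.
\item[(c)] If $p/\log_2p\ge420L^2/\eps$, the additive codes of Theorem~\ref{thm:char}. Their alphabet size is $q_0^{2\lceil2L/\eps\rceil}$.
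\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that pairwise distinct codewords $c_1,\dots,c_L$ satisfy some $\cV\in\cP$. Take $\psi$ from Lemma~\ref{lem:implied} and apply it to the tuple $(c_1,\dots,c_L)$. The result is an $r$-tuple of codewords that satisfies $\psi(\cV)$. For some $a\ne b$ the form $y_a-y_b$ vanishes on $\ker\psi$. So $c_a-c_b\ne0$ is a linear combination of the members of the new tuple, and that tuple is nonzero.

The profile $\psi(\cV)$ is $\lambda$-dense and has at most $T$ distinct subspaces. By Lemma~\ref{lem:types} it is $(\lambda,T)$-stable. Each of the three codes excludes it, a contradiction.
\end{proof}

\section{Consequences}\label{sec:cons}

\subsection{Subspace Designs and List Recovery}

An additive code $\cC\subseteq(\Fz^m)^n$ is a \emph{$(\tau,L)$-subspace design code} if every $\Fz$-subspace $A\subseteq\cC$ of dimension at most $L$ satisfies
\[
\sum_{i=1}^n\dim A_i\le\tau n\dim A,\qquad\text{where }A_i=\{c\in A:c[i]=0\}.
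\]

\begin{corollary}\label{cor:design}
If $p/\log_2p\ge420L^2/\eps$, then for every $n\ge5$ there is an explicit $(R+\eps,L)$-subspace design code in $(\Fz^m)^n$ of rate at least $R$ with $m=2\lceil2L/\eps\rceil$. For arbitrary $q_0$, there are such codes for infinitely many $n$ with
\[
m=O\Bigl(\frac L\eps\Bigl(L^2+\log_{q_0}\frac1\eps\Bigr)\Bigr).
\]
\end{corollary}
\begin{proof}
Take the code of Theorem~\ref{thm:char} in the first case, and that of Theorem~\ref{thm:add} with $M=q_0^{L^2}$ in the second. Each excludes all $\lambda$-dense profiles of locality at most $L$. For the second code this follows from Lemma~\ref{lem:types}, since $\Fz^L$ has at most $M$ subspaces.

We now use the duality of~\cite{BCDZ25a,GGH26}. Suppose that $A$ violates the design inequality with $\tau=\lambda$, and that its dimension $r\le L$ is least possible. A basis of $A$ identifies it with $\Fz^r$, and this basis is a nonzero tuple satisfying the profile $V_i=A_i^\perp$. Every nonzero $U\subseteq\Fz^r$ is $(A')^\perp$ for a proper subspace $A'$ of $A$. By minimality,
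\[
\sum_i\rk_i(U)=\sum_i\bigl(\dim A_i-\dim(A_i\cap A')\bigr)>\lambda n(\dim A-\dim A')=\lambda n\dim U .
\]
So the profile is $\lambda$-dense, a contradiction.
\end{proof}

\begin{remark}[List recovery at capacity]
It is known that a $(\tau,O(b/\eps))$-subspace design code is list-recoverable from radius $1-\tau-\eps$, with input lists of size $b$ and output lists of size $(b/(\tau+\eps))^{O(1+\tau/\eps)}$~\cite{BCDZ25b,GGH26}. Taking $q_0$ to be a prime of size $\mathrm{poly}(b/\eps)$ in Corollary~\ref{cor:design} gives such codes with $\tau=R+\eps$ and alphabet size $(2b/\eps)^{O(b/\eps^2)}$. The corresponding bound in~\cite{CWZZ26} is $2^{O(b/\eps^4)}$.
\end{remark}

\subsection{List Decoding}

A code of length $n$ is \emph{$(\rho,L)$ average-radius list-decodable} if no $L+1$ distinct codewords have average Hamming distance at most $\rho n$ from one word. For a partition $\Pi$ and a set $S$, let $|\Pi(S)|$ be the number of parts that meet $S$. Write $x_+=\max(x,0)$.

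The hypothesis of the next lemma is the weak partition connectivity used in~\cite{AGL24a}. The partition in its proof is modelled on that of Chen and Zhang~\cite{CZ25}.

\begin{lemma}\label{lem:ldstable}
Let $S_1,\dots,S_n\subseteq\{0,\dots,r\}$ satisfy $\sum_i(|\Pi(S_i)|-1)_+\ge\lambda n(|\Pi|-1)$ for every partition $\Pi$ of $\{0,\dots,r\}$. With the convention $y_0=0$, let
\[
V_i=\{y\in\Fz^r:y_a=y_b\text{ for all }a,b\in S_i\}.
\]
Then $(V_1,\dots,V_n)$ is $(\lambda,r)$-stable.
\end{lemma}
\begin{proof}
Let $E\subseteq K^r$ have dimension $d$. Choose $d$ coordinates that are independent on $E$. Setting them to zero one at a time gives a flag $E=E_0\supset E_1\supset\dots\supset E_d=0$. By Lemma~\ref{lem:cut}, heights do not increase along this flag. The \emph{level} of $b\in\{0,\dots,r\}$ is the least $e$ such that $y_b$ vanishes on $E_e$. Every level $0,\dots,d$ occurs, so the levels form a partition $\Pi$ with $d+1$ parts.

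Call an index $b$ of level $e\ge1$ \emph{bad at $P$} if $y_b$ vanishes on $E_{e-1}(P)$. By Lemma~\ref{lem:cut}, each of $1,\dots,r$ is bad at no more than $h(E)$ rational places.

Fix $P=P_{i,j}$ with $S_i\ne\emptyset$. Choose one element of $S_i$ from each level that $S_i$ meets, and let $b^*$ be the one of lowest level. If another chosen element $b$ has level $e$, then the form $y_b-y_{b^*}$ lies in $V_i^\perp$, vanishes on $E_e(P)$, and agrees with $y_b$ on $E_{e-1}(P)$. As in Lemma~\ref{lem:types}, those forms for which $b$ is not bad at $P$ are independent on $E(P)$. Thus
\[
\rk_i(E(P))\ge(|\Pi(S_i)|-1)_+-\#\{b:b\text{ is bad at }P\}.
\]
This also holds when $S_i=\emptyset$. The sum of the right side over the $ns$ places is at least $\lambda nsd-r\,h(E)$.
\end{proof}

\begin{corollary}\label{cor:ld}
For every $L\ge1$ there are explicit families of rate at least $R$ that are $(\frac L{L+1}(1-R-\eps),L)$ average-radius list-decodable, of both of the following kinds:
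\begin{enumerate}
\item[(a)] linear codes over a field of size at most $(4L^3/\eps)^{8L^3/\eps}$;
\item[(b)] additive codes with alphabet size at most $(2L\lceil L/\eps\rceil)^{2\lceil L/\eps\rceil}$.
\end{enumerate}
\end{corollary}
\begin{proof}
Take the codes of Theorems~\ref{thm:lin} and~\ref{thm:add} with $q_0=2$ and $M=L$. Suppose that distinct codewords $c_0,\dots,c_L$ have average distance at most $\frac L{L+1}(1-\lambda)n$ from a word $v$. Let $S_i=\{b:c_b[i]=v[i]\}$, and put $\wt(J)=\sum_i(|S_i\cap J|-1)_+$. Then $\wt(\{0,\dots,L\})\ge\lambda nL$.

Following~\cite{AGL24a}, take a minimal set $J$ with $|J|\ge2$ and $\wt(J)\ge\lambda n(|J|-1)$. For a partition $\Pi$ of $J$ into at least two parts, minimality gives
\[
\sum_i(|\Pi(S_i\cap J)|-1)_+=\wt(J)-\sum_{I\in\Pi}\wt(I)\ge\lambda n(|\Pi|-1).
\]
Relabel so that $J=\{0,\dots,r\}$. The nonzero tuple $(c_1-c_0,\dots,c_r-c_0)$ satisfies the profile of Lemma~\ref{lem:ldstable} for the sets $S_i\cap J$. Since $r\le L$, this profile is $(\lambda,L)$-stable. Both codes exclude it, a contradiction.
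\end{proof}

\begin{thebibliography}{MRRSW20}
\small

\bibitem[AEL95]{AEL95}
N.~Alon, J.~Edmonds, and M.~Luby. Linear time erasure codes with nearly optimal recovery. In \emph{FOCS}, 1995.

\bibitem[AGG26]{AGG26}
O.~Alrabiah, R.~Goyal, and V.~Guruswami. Preprint on explicit Reed--Solomon codes achieving list-decoding capacity, 2026. Cited as described in~\cite{XYZ26}.

\bibitem[AGL24a]{AGL24a}
O.~Alrabiah, V.~Guruswami, and R.~Li. Randomly punctured Reed--Solomon codes achieve list-decoding capacity over linear-sized fields. In \emph{STOC}, 2024.

\bibitem[AGL24b]{AGL24b}
O.~Alrabiah, V.~Guruswami, and R.~Li. AG codes have no list-decoding friends: Approaching the generalized Singleton bound requires exponential alphabets. In \emph{SODA}, 2024.

\bibitem[BCDZ25a]{BCDZ25a}
J.~Brakensiek, Y.~Chen, M.~Dhar, and Z.~Zhang. From random to explicit via subspace designs with applications to local properties and matroids. Preprint, 2025.

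\bibitem[BCDZ25b]{BCDZ25b}
J.~Brakensiek, Y.~Chen, M.~Dhar, and Z.~Zhang. Combinatorial bounds for list recovery via discrete Brascamp--Lieb inequalities. Preprint, 2025.

\bibitem[CWZZ26]{CWZZ26}
K.~Cheng, R.~Wu, Z.~Zhang, and J.~Zhu. Alphabet-efficient subspace design codes via dimension-free adaptive sampling. arXiv:2612.28872.

\bibitem[CZ25]{CZ25}
Y.~Chen and Z.~Zhang. Explicit folded Reed--Solomon and multiplicity codes achieve relaxed generalized Singleton bounds. In \emph{STOC}, 2025.

\bibitem[GGH26]{GGH26}
R.~Goyal, V.~Guruswami, and J.-T.~Hsieh. Explicit constant-alphabet subspace design codes. arXiv:2604.15218.

\bibitem[GK16]{GK16}
V.~Guruswami and S.~Kopparty. Explicit subspace designs. \emph{Combinatorica}, 36(2):161--185, 2016.

\bibitem[GS96]{GS96}
A.~Garcia and H.~Stichtenoth. On the asymptotic behaviour of some towers of function fields over finite fields. \emph{J. Number Theory}, 61(2):248--273, 1996.

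\bibitem[GSR03]{GSR03}
A.~Garcia, H.~Stichtenoth, and H.-G.~R\"uck. On tame towers over finite fields. \emph{J. Reine Angew. Math.}, 557:53--80, 2003.

\bibitem[GX12]{GX12}
V.~Guruswami and C.~Xing. Folded codes from function field towers and improved optimal rate list decoding. In \emph{STOC}, 2012.

\bibitem[GXY18]{GXY18}
V.~Guruswami, C.~Xing, and C.~Yuan. Subspace designs based on algebraic function fields. \emph{Trans. Amer. Math. Soc.}, 370, 2018.

\bibitem[Hes02]{Hes02}
F.~Hess. Computing Riemann--Roch spaces in algebraic function fields and related topics. \emph{J. Symbolic Comput.}, 33(4):425--445, 2002.

\bibitem[JS25]{JS25}
F.~G.~Jeronimo and N.~Shagrithaya. Probabilistic guarantees to explicit constructions: Local properties of linear codes. arXiv:2510.06185.

\bibitem[Liu26]{Liu26}
S.~Liu. Efficient construction of subspace design codes over constant alphabet. arXiv:2610.19691.

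\bibitem[LMS25]{LMS25}
M.~Levi, J.~Mosheiff, and N.~Shagrithaya. Random Reed--Solomon codes and random linear codes are locally equivalent. Preprint, 2025.

\bibitem[MRRSW20]{MRRSW20}
J.~Mosheiff, N.~Resch, N.~Ron-Zewi, S.~Silas, and M.~Wootters. LDPC codes achieve list decoding capacity. In \emph{FOCS}, 2020.

\bibitem[SAKSD01]{SAKSD01}
K.~W.~Shum, I.~Aleshnikov, P.~V.~Kumar, H.~Stichtenoth, and V.~Deolalikar. A low-complexity algorithm for the construction of algebraic-geometric codes better than the Gilbert--Varshamov bound. \emph{IEEE Trans. Inf. Theory}, 47(6):2225--2241, 2001.

\bibitem[Sti09]{Sti09}
H.~Stichtenoth. \emph{Algebraic Function Fields and Codes}. Springer, second edition, 2009.

\bibitem[SV86]{SV86}
K.-O.~St\"ohr and J.~F.~Voloch. Weierstrass points and curves over finite fields. \emph{Proc. London Math. Soc.}, 52(1):1--19, 1986.

\bibitem[XYZ26]{XYZ26}
C.~Xing, C.~Yuan, and R.~Zhu. Explicit one-point algebraic geometry codes achieving list decoding capacity. arXiv:2612.40389.

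\end{thebibliography}

\end{document}
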